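\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}

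\begin{document}

\title{Microscopic derivation of critical and supercritical quasi-geostrophic models from stochastic point vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ particles on the $d$-dimensional torus, driven by independent $\sigma$-stable or Brownian noises, $0<\sigma\le2$, and interacting through an odd divergence-free kernel of size $|x|^{-s-1}$. We prove quantitative propagation of chaos in relative entropy for all $s<\min\{d,1+\sigma\}$, as long as the limit solution is smooth. This goes one full derivative beyond the range $s<\sigma$ in which the dissipation controls the symmetrized interaction. For Riesz kernels, neither a mollification nor a cutoff is needed. For the surface quasi-geostrophic equation with dissipation of any order, we obtain the optimal rate $N^{-1/2}$ and a central limit theorem, and the rate is uniform in time in the critical and subcritical cases. For Brownian noise in dimensions two and three, we obtain the mean-field limit of conservative Riesz flows in the whole potential range $s<d$. The proof corrects the relative entropy by a sup-convolution of the one-dimensional projections of the empirical measure.
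\end{abstract}

\noindent{\bf MSC2020 subject classification:} 60K35, 60H10, 60F05, 35Q35, 35R11.

\section{Introduction}

The purpose of this paper is to derive dissipative active scalar equations from point vortices, in regimes where the interaction is stronger than the noise at small scales. The equations are
\begin{equation}\label{eq:PDE}
\partial_t\rho-\cL\rho+\mathrm{div}\big(\rho\,K*\rho\big)=0,\qquad (t,x)\in[0,T]\times\TT^d,\quad d\ge2,
\end{equation}
and the particle system is
\begin{equation}\label{eq:SDE}
\dd X^{i,N}_t=\frac1N\sum_{j\ne i}K\big(X^{i,N}_t-X^{j,N}_t\big)\,\dd t+\dd L^i_t,\qquad i=1,\dots,N,
\end{equation}
where:
\begin{itemize}
\item the $L^i$ are independent symmetric L\'evy processes with generator $\cL$, the model case being $\cL=-(-\Delta)^{\sigma/2}$ with $\sigma\in(0,2]$;
\item the kernel $K$ is odd, divergence-free, and bounded by $A|x|^{-s-1}$. The model case is $K=J\nabla g_s$, where $J$ is an antisymmetric matrix and $g_s(x)\approx|x|^{-s}$ is the Riesz potential. For $d=2$ and $s=1$, \eqref{eq:PDE} is the surface quasi-geostrophic (SQG) equation.
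\end{itemize}

Simon and Olivera \cite{SO} derive equations of this type on $\RR^d$, with a rate, from a regularized version of \eqref{eq:SDE}. They mollify the kernel at a scale much larger than the distance between particles, and they truncate the drift. For the SQG family, their assumptions require $\sigma>1$ and $s<\sigma$. It is natural to ask whether the true system \eqref{eq:SDE} converges, whether it still does so in the critical and supercritical regimes $s\ge\sigma$, and how large the error really is.

Let $f^N_t$ be the joint law of the particles. Our main result, Theorem \ref{th:main}, states that for $s<\min\{d,1+\sigma\}$,
\[
\sup_{t\in[0,T]}\frac1NH\big(f^N_t\,|\,\rho_t^{\otimes N}\big)\le C\Big(\frac1NH\big(f^N_0\,|\,\rho_0^{\otimes N}\big)+N^{-\theta}\Big),
\]
where $H$ is the relative entropy and $\theta\in(0,1]$ is explicit. One can take $\theta=1$ whenever $s\le d-1$, and in particular for SQG with any $\sigma>0$. The empirical measure
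\[
\mu^N_t:=\frac1N\sum_{i=1}^N\delta_{X_t^{i,N}}
\]
then converges at the rate $N^{-1/2}$ (Corollary \ref{cor}). This rate is optimal, since the fluctuations are Gaussian (Theorem \ref{th:clt}).

\medskip

Let us describe the proof. The growth of the relative entropy is governed by
\begin{equation}\label{eq:Q}
Q_\varphi(\xi):=\frac12\iint\big(\nabla\varphi(x)-\nabla\varphi(y)\big)\cdot K(x-y)\,\xi(\dd x)\xi(\dd y),
\end{equation}
with $\varphi=-\log\rho$ and $\xi=\mu^N-\rho$. A pair of particles at distance $r$ contributes a multiple of $r^{-s}$ to $Q_\varphi$, while confining the pair at that distance costs only a multiple of $r^{-\sigma}$ in entropy dissipation. So for $s>\sigma$, the entropy and its dissipation cannot bound $Q_\varphi$.

However, a tight cluster does not contribute to \eqref{eq:Q} through its internal interactions if $\nabla\varphi$ is constant on it. We therefore add to the entropy a corrector whose effect is to replace $\varphi$ by a test function that depends on the configuration and is flat on clusters. By Fourier decomposition it suffices to treat plane waves $\varphi(x)=w(k\cdot x)$. We project $\xi$ by $x\mapsto k\cdot x$, integrate twice, and take a sup-convolution of the resulting function. A concentration of mass creates a convex corner, which a smooth profile cannot touch from above. As a result, two particles at distance $r$ contribute to the corrected form only if the surrounding balls of radius $r'\ge r$ have mass at most $Cr'^{\,\alpha}$, for an exponent $\alpha\le1$ of our choice. Under this constraint the dissipation controls the singularity up to $s<\alpha+\sigma$. The corrector is at most quadratic in $\xi$, which allows us to reach the optimal rate.

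\subsection*{Related works}

For the Biot--Savart kernel with Brownian noise, propagation of chaos goes back to Osada \cite{Osada} and to Fournier, Hauray and Mischler \cite{FHM}. Jabin and Wang \cite{JW} obtained the sharp entropy bound for kernels in $W^{-1,\infty}$, which corresponds to $s=0$. See \cite{GLM} for uniformity in time and \cite{WZZ} for fluctuations. Salem \cite{Salem} adapted the compactness method of \cite{FHM} to stable noise, for Keller--Segel models. That method bounds the symmetrized interaction by the Fisher information, so it stops at $s=\sigma$. With stable noise, rates are also known for moderate interactions when $\sigma>1$ \cite{SO,HJMRZ}, and for H\"older kernels when $\sigma<1$ \cite{HRW}.

Without noise, the modulated energy method covers all Riesz flows with $s<d$ \cite{Serfaty,NRS}. With additive Brownian noise it is restricted to $s<d-2$ \cite{RS,HCRS}. The modulated free energy \cite{BJW,CRS} removes this restriction for gradient flows, by a cancellation which fails for conservative flows (see \cite[Section 1.5]{Serfaty}). Within that method, Delgadino, Gvalani and Rosenzweig \cite{DGR} recently obtained errors of order $1/N$ and Gaussian fluctuations for $s<d/2$. Duality methods for kinetic systems now reach the planar Coulomb force \cite{DJ} and the range $s<(d-1)/2$ \cite{NN}. The deterministic method of \cite{NS} treats super-Coulomb kernels on time intervals which shrink as $N\to\infty$. To our knowledge, no earlier result derives the critical or supercritical dissipative SQG equation from point vortices, or covers conservative Riesz flows with additive noise for all $s<3$ in dimension three.

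We borrow several ideas. The entropy framework is that of \cite{JW}, and the symmetrization \eqref{eq:Q} is classical \cite{Schochet}. Sup-convolutions and contact sets come from the theory of viscosity solutions \cite{CIL}, and in one dimension they are closely related to sticky particles \cite{BG}. The use of an observable which does not see the internal motion of clusters is inspired by Graf's work on $N$-body scattering \cite{Graf}. The corrector and the estimates on it appear to be new.

We do not treat $s\ge1+\sigma$. Unlike \cite{SO}, we do not treat the whole space or kernels with nonzero divergence.

\subsection*{Outline of the paper}

Section \ref{sec:results} contains the assumptions, the results and some examples. Section \ref{sec:prelim} reduces the problem to smooth kernels and computes the evolution of the entropy. In Section \ref{sec:proof} we build the corrector and prove Theorem \ref{th:main}. Corollary \ref{cor} and Theorem \ref{th:clt} are proved in Section \ref{sec:clt}. Three intermediate lemmas are proved in Appendix \ref{sec:app}.

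\section{Main results and examples of applications}\label{sec:results}

\subsection{Some notations}

\begin{itemize}
\item We write $\TT=\RR/\ZZ$. For $x\in\TT^d$, $|x|$ is the distance to the origin and $B(x,r)$ is the closed ball. Densities are identified with measures, and $\langle g,m\rangle=\int g\,\dd m$.
\item The Sobolev space $\HH^r$ has norm $\|g\|_{\HH^r}=\|(1-\Delta)^{r/2}g\|_{\LL^2}$. The relative entropy is $H(f|g)=\int f\log(f/g)$.
\item We set $\nabla_zg(x):=g(x+z)-g(x)$. For a function of $X=(x_1,\dots,x_N)$, $\nabla^i_z$ is this difference in the variable $x_i$.
\item We fix an even smooth probability density $V$ on $\RR^d$ supported in $\{|x|\le1/4\}$. For $\eps\in(0,1]$ we view $V_\eps=\eps^{-d}V(\cdot/\eps)$ as a function on $\TT^d$.
\item If $K$ is odd and $|x||K(x)|$ is integrable, convolutions are principal values:
$K*g(x):=\int K(y)\big(g(x-y)-g(x)\big)\dd y$. We call $K$ divergence-free if $\mathrm{div}(K*g)=0$ for all smooth $g$. We also set
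\begin{equation}\label{eq:S}
S_\zeta\varphi(x):=\int\big(\nabla\varphi(x)-\nabla\varphi(y)\big)\cdot K(x-y)\,\zeta(y)\,\dd y .
\end{equation}
\end{itemize}

\subsection{Setting and hypothesis}

\begin{assumption}\label{assump}
Let $d\ge2$, $N\ge2$ and $\sigma\in(0,2]$.
\begin{enumerate}
\item \emph{(Noise)} If $\sigma=2$, then $\cL=c_0\Delta$ with $c_0>0$. If $\sigma<2$, then $\cL$ generates a pure jump L\'evy process on $\TT^d$ whose L\'evy measure $\nu$ is symmetric and satisfies
\[
\int|z|^2\nu(\dd z)<\infty,\qquad\int\big(1-\cos(2\pi n\cdot z)\big)\nu(\dd z)\ge c_0|n|^\sigma\quad(n\in\ZZ^d).
\]
\item \emph{(Kernel)} $K$ is odd and divergence-free, and $|K(x)|\le A|x|^{-s-1}$, with
\[
0<s<\min\{d,1+\sigma\}.
\]
\item \emph{(Limit solution and initial condition)} $\rho$ is a smooth solution of \eqref{eq:PDE} on $[0,T]$, and each $\rho_t$ is a positive probability density. The initial positions are independent of the noises, and their law $f_0^N$ is symmetric with finite entropy.
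\item \emph{(Relation between parameters)} $\theta\in(0,1]$ and, if $s>\sigma$,
\begin{equation}\label{eq:theta}
\frac1\theta>\frac1{d-s}+\frac12-\frac1{2(s-\sigma)} .
\end{equation}
\end{enumerate}
\end{assumption}

Point 1 includes all non-degenerate symmetric $\sigma$-stable processes. Since $s-\sigma<1$, the value $\theta=\min\{1,d-s\}$ is always allowed. We consider two particle systems.
\begin{itemize}
\item \textbf{Case 1} (point vortices). Here $K=J\nabla g_s$, with $J$ a constant antisymmetric matrix and $g_s=\sum_{n\ne0}|n|^{s-d}e^{2\pi\ii n\cdot x}$. We also allow the logarithmic kernel $J\nabla g_0$, which satisfies the bound of point 2 for every $s>0$. The particles solve \eqref{eq:SDE}, and we set $\eps_N=0$.
\item \textbf{Case 2} (mollified interactions). Here $K$ is any kernel as in Assumption \ref{assump}. The particles solve \eqref{eq:SDE} with $K*V_{\eps_N}$ in place of $K$, where $\eps_N\in(0,1]$ is arbitrary.
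\end{itemize}
The first system is well defined by the following lemma, proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:coll}
In \textbf{Case 1}, for any absolutely continuous initial law, \eqref{eq:SDE} has a unique global strong solution. Almost surely, the distances between particles are bounded away from zero on bounded time intervals.
\end{lemma}

\subsection{Statement of the results}

\begin{theorem}\label{th:main}
Under Assumption \ref{assump}, in both cases, there is a constant $C$, independent of $N$, $\eps_N$ and $f_0^N$, such that
\[
\sup_{t\in[0,T]}\frac1NH\big(f^N_t\,|\,\rho_t^{\otimes N}\big)\le C\Big(\frac1NH\big(f^N_0\,|\,\rho_0^{\otimes N}\big)+N^{-\theta}+\eps_N^4\Big).
\]
If $\rho$ is a global solution and $\sup_{t\ge0}\|\rho_t\|_{C^n}<\infty$ for every $n$, then $C$ is independent of $T$.
\end{theorem}

\begin{corollary}\label{cor}
Assume in addition that $f_0^N=\rho_0^{\otimes N}$ and $\eps_N\le N^{-\theta/4}$. Let $f^{N,j}_t$ be the law of the first $j$ particles. Then, for $t\in[0,T]$, $j\le N$ and $\eta\in(0,1]$,
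\begin{align*}
\|f^{N,j}_t-\rho_t^{\otimes j}\|_{\LL^1}&\le C\sqrt j\,N^{-\theta/2},\\
\EE\big[\|\mu^N_t-\rho_t\|^2_{\HH^{-r}}\big]^{1/2}&\le C_rN^{-\theta/2}&&(r>d/2),\\
\EE\big[\|V_\eta*\mu^N_t-\rho_t\|^2_{\HH^r}\big]^{1/2}&\le C_r\big(\eta^2+\eta^{-r-d/2}N^{-\theta/2}\big)&&(r\ge0).
\end{align*}
The constants are independent of $T$ under the last hypothesis of Theorem \ref{th:main}.
\end{corollary}

To describe the fluctuations, let $\varphi_T$ be a smooth real function, and let $\varphi$ be the smooth solution of the backward linearized equation
\begin{equation}\label{eq:back}
\partial_t\varphi+\cL\varphi+S_{\rho_t}\varphi=0\quad\text{on }[0,T]
\end{equation}
with terminal value $\varphi_T$ (see Section \ref{sec:clt} for its existence). Set
\[
\Sigma^2:=\mathrm{Var}_{\rho_0}(\varphi_0)+\int_0^T\big\langle\cL(\varphi_t^2)-2\varphi_t\cL\varphi_t,\rho_t\big\rangle\,\dd t .
\]

\begin{theorem}\label{th:clt}
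Under Assumption \ref{assump}, if $f_0^N=\rho_0^{\otimes N}$, then
\[
\Big|\EE\Big[e^{\ii\sqrt N\langle\varphi_T,\mu^N_T-\rho_T\rangle}\Big]-e^{-\Sigma^2/2}\Big|\le C_{\varphi,T}\sqrt N\,\big(N^{-\theta}+\eps_N^2\big).
\]
In particular, if $\theta>1/2$ and $\eps_N=o(N^{-1/4})$, then $\sqrt N\langle\varphi_T,\mu_T^N-\rho_T\rangle$ converges in law to a centered Gaussian variable of variance $\Sigma^2$.
\end{theorem}

\subsection{Examples of applications}

We take $\cL=-(-\Delta)^{\sigma/2}$, and all examples belong to \textbf{Case 1}. Positivity of $\rho$ is not a restriction. Indeed, if $\vartheta$ is a smooth solution with zero mean, then $\rho=1+\vartheta/M$ is positive for large $M$, and it solves \eqref{eq:PDE} with kernel $MK$.
\begin{enumerate}
\item \textsc{$2d$ SQG equation.} Here $s=1$. Every $\sigma\in(0,2]$ is allowed, with $\theta=1$. For independent initial positions, the total relative entropy of the $N$ vortices is therefore bounded uniformly in $N$. For $\sigma\ge1$, smooth solutions are global with bounded derivatives \cite{CW,KNV,Dong}, so the bound is uniform in time. For $\sigma<1$ it holds on every compact interval on which the solution is smooth.

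\item \textsc{Turbulence model.} The velocity is $\nabla^\perp(-\Delta)^{(\eta-1)/2}\rho$ with $\eta\in(0,1)$, so that $d=2$ and $s=1+\eta$; see \cite{CCCGW} for smooth solutions. The condition $\eta<\sigma-1$ of \cite{SO} becomes $\eta<\sigma$, so the whole family is covered as soon as $\sigma\ge1$. For $\sigma=1$, we can take $\theta=1$ if $s<\sqrt2$.

\item \textsc{$2d$ Navier--Stokes equation.} For the Biot--Savart kernel, every order of dissipation $\sigma\in(0,2]$ is allowed, with $\theta=1$.

\item \textsc{Conservative Riesz flows with Brownian noise.} For $\sigma=2$ we cover $s<\min\{d,3\}$, which is the whole potential range when $d\le3$. We can take $\theta=1$ for all $s<2$ if $d=2$, for $s<1+\sqrt2$ if $d=3$, and for all $s<3$ if $d\ge4$.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Auxiliary exponents and the regular setting}\label{sec:reg}

We fix $\alpha,\beta\in(0,1]$ and $\tau$ such that, with $\kappa:=1/\alpha-1$,
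\begin{equation}\label{eq:exp}
\max\{0,s-\alpha\}<\tau<\min\{s,\sigma\},\qquad\beta<d-s,\qquad\frac1\beta\le\frac1\theta+\frac\kappa2 .
\end{equation}
If $d-s>1$, take $\alpha=\beta=1$. Otherwise, point 4 of Assumption \ref{assump} allows us to take $\beta$ close to $d-s$ and $\alpha$ slightly larger than $\max\{0,s-\sigma\}$. We will use two consequences:
\begin{equation}\label{eq:exp2}
\alpha\theta<d-s,\qquad(\delta^\kappa/N)^\beta\le C(\delta^2+N^{-\theta})\quad\text{for }0<\delta\le2 .
\end{equation}
The first follows from $1/\beta\le(1+\kappa)/\theta$. For the second, put $y=\max\{\delta,N^{-\theta/2}\}$. Then $\delta^\kappa/N\le y^{\kappa+2/\theta}$, and $\beta(\kappa+2/\theta)\ge2$.

Until Section \ref{sec:concl} we work in the following \emph{regular setting}. The kernel $K$ is smooth and satisfies point 2 of Assumption \ref{assump}. The noise is of pure jump type, and $f_0^N$ is smooth and positive. The smooth positive probability density $\rho$ is only required to solve \eqref{eq:PDE} up to a residual
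\[
R:=\partial_t\rho-\cL\rho+\mathrm{div}(\rho\,K*\rho),
\]
which has zero mean. Constants may depend on $d$, the exponents, $c_0$, and upper bounds for $A$, $\int|z|^2\nu(\dd z)$ and $\sup_t\|\log\rho_t\|_{C^1}$. They never depend on $N$ or on derivatives of $K$.

For a configuration $X$ we write $\mu=\frac1N\sum_i\delta_{x_i}$, $\xi=\mu-\rho$ and $\bb_i(X)=K*\mu(x_i)$; note that $K(0)=0$. Since $\bb$ is smooth and divergence-free, $f^N_t$ is smooth, positive and symmetric. For $F$ Lipschitz,
\begin{equation}\label{eq:gen}
\frac{\dd}{\dd t}\int f^N_tF=\cA(f_t^N,F),\qquad
\cA(f,F):=\int f\,\bb\cdot\nabla F-\frac12\sum_{i=1}^N\iint\nabla_z^if\,\nabla^i_zF\,\nu(\dd z)\dd X .
\end{equation}
Finally, $S_1\chi=0$ because $K$ is odd and divergence-free. We may thus replace $\zeta(y)$ by $\zeta(y)-\zeta(x)$ in \eqref{eq:S}. As $s<d$, this gives
\begin{equation}\label{eq:Sbound}
\|S_\zeta\chi\|_{\LL^\infty}\le C\|\nabla\zeta\|_{\LL^\infty}\|\nabla\chi\|_{\LL^\infty}.
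\end{equation}

\subsection{Entropy, dissipation and conditional densities}

Fix a time, and let $f$ be any symmetric, positive, Lipschitz probability density on $(\TT^d)^N$. We write $\EE$ for the expectation under $f$. Let $X^\circ=(x_2,\dots,x_N)$, and write the conditional density of $x_1$ given $X^\circ$ as
\[
\rho(x_1)\,\big(1+v(x_1)\big)^2,\qquad1+v>0 .
\]
The function $v$ depends on $X^\circ$. The entropy and the dissipation per particle are
\[
h(f):=\frac1NH(f|\rho^{\otimes N}),\qquad
I(f):=\iint\rho^{\otimes N}\Big(\nabla^1_z\sqrt{f/\rho^{\otimes N}}\Big)^2\nu(\dd z)\dd X=\EE\iint\rho\,(\nabla_zv)^2\,\nu(\dd z)\dd x .
\]
The number $a=\langle1+v,\rho\rangle$ lies in $[0,1]$, so $\langle v^2,\rho\rangle=2(1-a)\le2(1-a^2)=2\mathrm{Var}_\rho(v)$. Plancherel's identity and point 1 of Assumption \ref{assump} then give
\begin{equation}\label{eq:v}
\|v\|_{\LL^2}\le C,\qquad\EE\big[\|v\|^2_{\HH^{\sigma/2}}\big]\le CI(f).
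\end{equation}
We will repeatedly use two identities. If a function $g$ on $\TT^d$ depends symmetrically on $X$, and $g^\circ$ depends only on $X^\circ$, then
\begin{equation}\label{eq:loo}
\EE\langle g,\xi\rangle=\EE\big[g(x_1)-\langle g,\rho\rangle\big],\qquad
\EE\big[g^\circ(x_1)-\langle g^\circ,\rho\rangle\big]=\EE\int g^\circ\rho\,(2v+v^2).
\end{equation}

Let $\Gamma$ be the $1$-periodic function equal to $a(1-a)/2$ on $[0,1]$. It is even, $\Gamma''=\delta_0-1$ on $\TT$, and $|\Gamma'|\le1/2$. For $k\in\ZZ^d\setminus\{0\}$ set
\begin{equation}\label{eq:D}
D_k(a):=\int\Gamma(a-k\cdot x)\,\xi(\dd x),\qquad\delta_k:=\|D_k'\|_{\LL^\infty}\le1 .
\end{equation}
Thus $D_k''$ is the image of $\xi$ under $x\mapsto k\cdot x$. This map sends Lebesgue measure to Lebesgue measure, so the image of $\rho$ has a density bounded by $\|\rho\|_{\LL^\infty}$.

\begin{lemma}\label{lem:conc}
Let $\Xi=\delta_k$, or let $\Xi=\|\langle\Phi,\xi\rangle\|$, where $\Phi$ is a deterministic map from $\TT^d$ to the unit ball of a separable Hilbert space. Then $\EE[\Xi^2]\le16\big(h(f)+2/N\big)$.
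\end{lemma}

\begin{proof}
Under $\rho^{\otimes N}$ we have $\PP(\Xi>r)\le2e^{-Nr^2/8}$. In the second case this is Hoeffding's inequality in Hilbert spaces \cite{Pinelis}. In the first case, $\delta_k$ is at most twice the uniform distance between the empirical and true distribution functions of the $k\cdot x_i$. That distance exceeds $r$ with probability at most $2e^{-2Nr^2}$ \cite{Massart}. Hence $\int e^{N\Xi^2/16}\rho^{\otimes N}\le3$, and we conclude by the inequality $\EE[F]\le H(f|\rho^{\otimes N})+\log\int e^F\rho^{\otimes N}$.
\end{proof}

\subsection{The equation for the relative entropy}

\begin{lemma}\label{lem:ent}
With $f=f_t^N$ and $\varphi=-\log\rho_t$,
\[
\frac{\dd}{\dd t}h(f)\le-I(f)+\EE\big[Q_\varphi(\xi)\big]+C\|R\|_{\LL^\infty}I(f)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $G=f/\rho^{\otimes N}$, and let $\cL_1$ be $\cL$ acting on $x_1$. Using $\mathrm{div}\,\bb=0$, the definition of $R$ and symmetry, we find
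\[
\frac{\dd}{\dd t}h=\EE\Big[\cL_1\log G-\frac{\cL\rho}\rho(x_1)\Big]+\EE\big\langle\nabla\varphi\cdot K*\xi,\mu\big\rangle-\EE\Big[\frac R\rho(x_1)\Big].
\]
By the symmetry of $\nu$, the first term equals
\[
-\iint\rho^{\otimes N}\big(\nabla^1_zG-G\,\nabla^1_z\log G\big)\nu(\dd z)\dd X .
\]
This is at most $-I(f)$, because $b-a-a\log(b/a)\ge(\sqrt b-\sqrt a)^2$. Next, $\langle\nabla\varphi\cdot K*\xi,\rho\rangle=-\int\nabla\rho\cdot K*\xi=0$. So $\mu$ can be replaced by $\xi$ in the second term, which then equals $\EE[Q_\varphi(\xi)]$ since $K$ is odd. The last term is $-\EE\int R\,(2v+v^2)$, and we bound it by \eqref{eq:v}.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

The main step is the following proposition. It holds for arbitrary densities $f$, which will be useful for the central limit theorem.

\begin{proposition}\label{prop:key}
There is an integer $n_0$, depending only on $d$ and the exponents, with the following property. Let $\lambda\in(0,1]$, let $\varphi(t,x)$ be smooth, and set $|\varphi|_*=\|\varphi_t\|_{C^{n_0}}+\|\partial_t\varphi_t\|_{C^{n_0}}$. There is a Lipschitz and differentiable function $\Psi^\varphi(t,X)$, symmetric in $X$, such that for every $t$ and every symmetric positive Lipschitz probability density $f$:
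\begin{enumerate}
\item[(a)] $\EE|\Psi^\varphi|\le C_d\,\lambda\,|\varphi|_*\big(h(f)+1/N\big)$, where $C_d$ depends only on $d$;
\item[(b)] $N|\nabla^i_z\Psi^\varphi(X)|\le C_\lambda|\varphi|_*\,\Xi(X)|z|$, where $0\le\Xi\le C$ and $\EE[\Xi^2]\le C\big(h(f)+1/N\big)$;
\item[(c)] for every $\eta>0$,
\[
\Big|\EE\big[Q_\varphi(\xi)+\partial_t\Psi^\varphi\big]+\cA(f,\Psi^\varphi)\Big|\le|\varphi|_*\Big(\eta I(f)+C_{\lambda,\eta}\big(h(f)+N^{-\theta}+\|R\|_{\LL^\infty}^2\big)\Big).
\]
\end{enumerate}
\end{proposition}

We first treat a single Fourier mode,
\[
\varphi(x)=w(k\cdot x),\qquad k\ne0,\qquad w(a)=\cos2\pi a\ \text{ or }\ w(a)=\sin2\pi a .
\]
We write $F\lesssim G$ if $F\le C|k|^pG$, where $C$ may also depend on $\lambda$, and $p$ depends only on $d$ and the exponents. We abbreviate $D=D_k$, $\delta=\delta_k$, $I=I(f)$ and
\[
\fh:=h(f)+N^{-\theta}.
\]

\subsection{The corrector}

Let $c(z)=\lambda^{-\alpha}|z|^{1+\alpha}/(1+\alpha)$. We define the sup-convolution and the corrector by
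\begin{equation}\label{eq:Psi}
\widehat D(b):=\max_{a\in\RR}\big\{D(a)-c(a-b)\big\},\qquad\Psi:=\int_0^1w''(b)\big(\widehat D(b)-D(b)\big)\dd b .
\end{equation}
The \emph{contact set} $\mathcal C$ consists of the points $a$ which achieve the maximum for some $b$. These definitions, like \eqref{eq:D}, make sense for any probability measure $\mu$. The next lemma is proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:1d}
Let $\mu$ be a probability measure on $\TT^d$.
\begin{enumerate}
\item[(i)] The set $\mathcal C$ is closed, and each $a\in\mathcal C$ is a maximizer for exactly one $b=:P(a)$. The map $P$ extends to a nondecreasing $C$-Lipschitz function on $\RR$ which is locally constant outside $\mathcal C$. It satisfies $P(a+1)=P(a)+1$ and $|P(a)-a|\le\lambda\delta^{1/\alpha}$. Moreover $0\le\widehat D-D\le\lambda\delta^2$.
\item[(ii)] If $a\in\mathcal C$ and $r>0$, then $\mu\{x:\mathrm{dist}_\TT(k\cdot x,a)\le r\}\le C_\lambda r^\alpha$.
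\item[(iii)] Let $\widetilde D,\widetilde P$ correspond to another probability measure, with the same $\rho$. If $|D'|,|\widetilde D'|\le\bar\delta$, then $\|P-\widetilde P\|_{\LL^\infty}\le\alpha^{-1}\bar\delta^{\,\kappa}\|D'-\widetilde D'\|_{\LL^\infty}$.
\end{enumerate}
\end{lemma}

Let us differentiate $\Psi$ with respect to $(t,X)$. Since $P$ is monotone, the maximizer $a(b)$ is unique for all but countably many $b$. By (ii) it differs from all the points $k\cdot x_i$, so $D$ is $C^1$ in $(a,t,X)$ near it. For such $b$, the envelope theorem shows that the derivative of $\widehat D(b)$ in $(t,X)$ is that of $D$ at the point $a(b)$. Both $D$ and $\widehat D$ are uniformly Lipschitz in $(t,X)$. By dominated convergence, $\Psi$ is differentiable everywhere, and
\begin{equation}\label{eq:dPsi}
N\nabla_{x_i}\Psi=\nabla\chi(x_i),\qquad\partial_t\Psi=-\langle\chi,\partial_t\rho\rangle,
\end{equation}
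where
\[
\chi(x):=\chi_0(k\cdot x),\qquad\chi_0(y):=\int_0^1w''(b)\big[\Gamma(a(b)-y)-\Gamma(b-y)\big]\dd b .
\]
The image of the measure $w''(b)\dd b$ under $b\mapsto a(b)$ is $(w'\circ P)'$. Hence $\chi_0''=(w'\circ P)'-w''$, that is,
\begin{equation}\label{eq:chi}
\chi_0'=w'\circ P-w'-\int_0^1(w'\circ P-w').
\end{equation}
The corrected test function $\varphi+\chi$ therefore satisfies $2Q_{\varphi+\chi}(\xi)=\iint q\,\dd\xi\,\dd\xi$, with
\[
q(x,y):=\big[w'(P(k\cdot x))-w'(P(k\cdot y))\big]\;k\cdot K(x-y).
\]

Since $P$ is Lipschitz, $|q(x,y)|\lesssim|x-y|^{-s}$. If $q(x,y)\ne0$, then by (i) there is a contact point within distance $|k||x-y|$ of $k\cdot y$. By (ii), with $A_0=C_\lambda(2|k|)^\alpha$, we get
\begin{equation}\label{eq:morrey}
q(x,y)\ne0\quad\Longrightarrow\quad\mu\big(B(y,r)\big)\le A_0r^\alpha\quad\text{for all }r\ge|x-y| .
\end{equation}
This property is what allows $s>\sigma$. To use it, define for a measure $m$ of mass at most one
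\begin{align*}
\varrho_m(y)&:=\inf\big\{r_0>0:\ m(B(y,r))\le A_0r^\alpha\text{ for all }r\ge r_0\big\},\\
\cU_m(x)&:=\int|x-y|^{-s}\,\mathbf 1_{\{|x-y|\ge\varrho_m(y)\}}\,m(\dd y).
\end{align*}
Let $\cG$ be the kernel of $(1-\Delta)^{-\tau/2}$ on $\TT^d$. It satisfies $0<\cG(x)\le C|x|^{\tau-d}$. The next lemma is also proved in Appendix \ref{sec:app}.

\begin{lemma}\label{lem:kato}
We have $\|\cG*\cU_m\|_{\LL^\infty}\le C(1+A_0)$. Moreover, for all $W\ge0$ and all $g$,
\[
\int Wg^2\le\|\cG*W\|_{\LL^\infty}\|g\|^2_{\HH^{\tau/2}} .
\]
\end{lemma}

\subsection{Removing one particle}

Let $m=\frac1N\sum_{j\ge2}\delta_{x_j}$ and $\mu^\circ=m+\rho/N$. We put a superscript $\circ$ on every object built from $\mu^\circ$ instead of $\mu$. These objects depend only on $X^\circ$, and so do
\[
\bar\delta:=\delta^\circ+1/N,\qquad\ell:=\bar\delta^{\,\kappa}/N,\qquad\fe:=\ell^\beta+N^{-\theta}.
\]
We have $\|D'-(D^\circ)'\|_{\LL^\infty}\le1/N$. Lemma \ref{lem:1d} and \eqref{eq:chi} give, whatever the position of $x_1$,
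\begin{equation}\label{eq:chib}
\|\nabla\chi\|_{\LL^\infty}+\|\nabla\chi^\circ\|_{\LL^\infty}\lesssim\bar\delta,\qquad\|\nabla\chi-\nabla\chi^\circ\|_{\LL^\infty}\lesssim\ell\lesssim1/N .
\end{equation}
By Lemma \ref{lem:conc} and \eqref{eq:exp2},
\begin{equation}\label{eq:e}
\EE[\bar\delta^2]+\EE[\fe]\lesssim\fh .
\end{equation}

Let $U(x):=\int q(x,y)\,\xi(\dd y)$, so that $2Q_{\varphi+\chi}(\xi)=\langle U,\xi\rangle$. By \eqref{eq:morrey}, $|U|\lesssim1+\cU_\mu$ and $|U^\circ|\lesssim1+\cU_m$. Lemma \ref{lem:kato} thus gives the deterministic bound
\begin{equation}\label{eq:Ukato}
\big\|\cG*|U|\big\|_{\LL^\infty}+\big\|\cG*|U^\circ|\big\|_{\LL^\infty}\lesssim1 .
\end{equation}

\begin{lemma}\label{lem:W}
Let $\omega(z)=N^{-\theta}|z|^{\alpha(1-\theta)-s}$ for $z\ne0$, and $\omega(0)=0$. There is a function $W\ge0$, depending only on $X^\circ$, such that for all $x$,
\[
|U(x)-U^\circ(x)|\lesssim W(x)+\omega(x-x_1),\qquad\|W\|_{\LL^1}\lesssim\fe,\qquad\|\cG*W\|_{\LL^\infty}\lesssim1 .
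\]
\end{lemma}

\begin{proof}
We have
\[
U(x)-U^\circ(x)=\int(q-q^\circ)(x,y)\,\xi^\circ(\dd y)-\frac1N\int q(x,y)\rho(y)\dd y+\frac1Nq(x,x_1).
\]
By \eqref{eq:chib} and the Lipschitz bounds on $P$ and $P^\circ$,
\begin{equation}\label{eq:qq}
|q-q^\circ|(x,y)\lesssim\psi_\ell(x-y),\qquad\psi_\ell(z):=\min\{\ell,|z|\}\,|z|^{-s-1}.
\end{equation}
Since $\psi_\ell(z)\le\ell^\beta|z|^{-s-\beta}$ and $s+\beta<d$, we have $\|\psi_\ell\|_{\LL^1}\le C\ell^\beta$. Since $m\le\mu$ and $m\le\mu^\circ$, \eqref{eq:morrey} shows that both $q$ and $q^\circ$ vanish when $|x-y|<\varrho_m(y)$. As $|\xi^\circ|\le m+\rho$, the first two terms are $\lesssim W(x)$, where
\[
W(x):=\fe+\int\psi_\ell(x-y)\,\mathbf 1_{\{|x-y|\ge\varrho_m(y)\}}\,m(\dd y).
\]
Then $\|W\|_{\LL^1}\lesssim\fe$ and $W\lesssim1+\cU_m$, so Lemma \ref{lem:kato} bounds $\cG*W$. Finally, if $q(x,x_1)\ne0$, then $x\neq x_1$, and $1/N\le A_0|x-x_1|^\alpha$ by \eqref{eq:morrey}. In that case $1/N\lesssim N^{-\theta}|x-x_1|^{\alpha(1-\theta)}$, which bounds the last term.
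\end{proof}

\subsection{The singular term}

\begin{lemma}\label{lem:sing}
Let $\gamma=(\sigma-\tau)/2>0$. For every $\Lambda\ge1$,
\[
\big|\EE\big[Q_{\varphi+\chi}(\xi)\big]\big|\lesssim\Lambda^{-\gamma}I+\Lambda^{2d+2+\gamma}\,\fh .
\]
\end{lemma}

\begin{proof}
\textsc{Step 1.} Let $Z=\|\rho U\|^2_{\HH^{-\tau/2}}$ and $Z^\circ=\|\rho U^\circ\|^2_{\HH^{-\tau/2}}$. We show that
\begin{equation}\label{eq:Z}
\EE[Z^\circ]\lesssim I+\fh .
\end{equation}
Set $F=\rho\,\cG*(\rho U)$ and $g(y)=\int F(x)q(x,y)\dd x$. Then $Z=\int FU=\langle g,\xi\rangle$. By \eqref{eq:Ukato} and the integrability of $|x|^{-s}$,
\[
\|F^\circ\|_{\LL^\infty}+\|g^\circ\|_{\LL^\infty}\lesssim1,\qquad\|g^\circ\|_{\LL^2}\lesssim\|F^\circ\|_{\LL^2}\lesssim(Z^\circ)^{1/2}.
\]
Write $g-g^\circ=\int(F-F^\circ)q\,\dd x+\int F^\circ(q-q^\circ)\dd x$. Lemma \ref{lem:W} and \eqref{eq:qq} give
\[
|g-g^\circ|\lesssim|\cdot|^{-s}*\cG*\big(W+\omega(\cdot-x_1)\big)+\fe .
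\]
We have $|\cdot|^{-s}*\cG\le C|\cdot|^{\tau-s}$. The convolution of this function with $\omega$ is bounded by $CN^{-\theta}$, because \eqref{eq:exp} and \eqref{eq:exp2} give
\[
(s-\tau)+\big(s-\alpha(1-\theta)\big)<s+\alpha\theta<d .
\]
Hence $|g-g^\circ|\lesssim\widetilde W$ everywhere, where $\widetilde W:=\fe+|\cdot|^{-s}*\cG*W$. This function depends only on $X^\circ$, and satisfies $\|\widetilde W\|_{\LL^1}\lesssim\fe$ and $\|\widetilde W\|_{\LL^\infty}\lesssim1$. Using \eqref{eq:loo}, then \eqref{eq:v} and \eqref{eq:e}, we obtain
\[
\EE[Z]\lesssim\EE\int|g^\circ|\,(|v|+v^2)+\EE\int\widetilde W(1+v^2)\lesssim\EE[Z^\circ]^{1/2}I^{1/2}+I+\fh .
\]
On the other hand, by \eqref{eq:Ukato} and Lemma \ref{lem:W},
\[
\|\rho(U-U^\circ)\|_{\HH^{-\tau/2}}^2\lesssim\big\|\cG*|U-U^\circ|\big\|_{\LL^\infty}\|U-U^\circ\|_{\LL^1}\lesssim\fe ,
\]
so $Z^\circ\lesssim Z+\fe$. Since $Z^\circ$ is bounded, \eqref{eq:Z} follows from Young's inequality.

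\medskip\noindent
\textsc{Step 2.} We bound the low frequencies of $\rho U^\circ$ by the entropy alone. For a deterministic smooth function $\zeta$,
\[
\int\zeta U^\circ=\langle S_\zeta\varphi,\xi^\circ\rangle+\langle S_\zeta\chi^\circ,\xi^\circ\rangle .
\]
To the first term we apply \eqref{eq:Sbound} and Lemma \ref{lem:conc}, noting that $\xi-\xi^\circ$ has total variation at most $2/N$. The second term is $\lesssim\bar\delta\,\|\nabla\zeta\|_{\LL^\infty}$ by \eqref{eq:Sbound} and \eqref{eq:chib}. Thus $\EE|\int\zeta U^\circ|^2\lesssim\|\nabla\zeta\|_{\LL^\infty}^2\fh$. Let $\Pi_\Lambda$ be the projection on the Fourier modes $|n|\le\Lambda$. Taking $\zeta=\rho\,e^{-2\pi\ii n\cdot x}$ and summing over $n$, we get
\begin{equation}\label{eq:low}
\EE\big[\|\Pi_{2\Lambda}(\rho U^\circ)\|_{\LL^2}^2\big]\lesssim\Lambda^{d+2}\,\fh .
\end{equation}

\medskip\noindent
\textsc{Step 3.} By \eqref{eq:loo} and Lemma \ref{lem:W}, with $\omega(0)=0$ and $\|\omega\|_{\LL^1}\le CN^{-\theta}$,
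\begin{equation}\label{eq:main}
\big|\EE\langle U,\xi\rangle\big|\lesssim\EE\Big|\int\rho U^\circ(2v+v^2)\Big|+\EE\int Wv^2+\fh .
\end{equation}
Split $v=v_1+v_2$ with $v_1=\Pi_\Lambda v$. By \eqref{eq:v}, $\|v_1\|_{\LL^\infty}\le C\Lambda^{d/2}$. Also $\|v_2\|_{\HH^{\tau/2}}\le\Lambda^{-\gamma}\|v\|_{\HH^{\sigma/2}}$. We write
\[
2v+v^2=(2v_1+v_1^2)+2v_2+v_2(2v_1+v_2).
\]
The first part has frequencies at most $2\Lambda$, and we use \eqref{eq:low}. For the second we use \eqref{eq:Z}. For the third we use the Cauchy--Schwarz inequality, Lemma \ref{lem:kato} and \eqref{eq:Ukato}. This gives
\begin{align*}
\EE\Big|\int\rho U^\circ(2v_1+v_1^2)\Big|&\lesssim\Lambda^{d/2}\,\EE\big[\|v\|_{\LL^2}\|\Pi_{2\Lambda}(\rho U^\circ)\|_{\LL^2}\big]\lesssim\Lambda^{d+1}(I\fh)^{1/2},\\
\EE\Big|\int\rho U^\circ v_2\Big|&\le\EE\big[(Z^\circ)^{1/2}\|v_2\|_{\HH^{\tau/2}}\big]\lesssim\Lambda^{-\gamma}(I+\fh),\\
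\EE\Big|\int\rho U^\circ v_2(2v_1+v_2)\Big|&\lesssim\EE\big[\|v_2\|_{\HH^{\tau/2}}\|v\|_{\HH^{\tau/2}}\big]\lesssim\Lambda^{-\gamma}I .
\end{align*}
In the same way, $\EE\int Wv^2\le2\EE\int W(v_1^2+v_2^2)\lesssim\Lambda^d\fh+\Lambda^{-2\gamma}I$. We insert these bounds in \eqref{eq:main} and apply Young's inequality.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

We continue with a single mode. By \eqref{eq:dPsi} and the definition of $R$,
\[
\bb\cdot\nabla\Psi=Q_\chi(\mu),\qquad\partial_t\Psi=-Q_\chi(\rho)-\langle\chi,\cL\rho\rangle-\langle\chi,R\rangle .
\]
Moreover $Q_\chi(\mu)-Q_\chi(\rho)=Q_\chi(\xi)+\langle S_\rho\chi,\xi\rangle$. By symmetry, the jump part of $\cA(f,\Psi)$ is $J_1+J_2$, where
\begin{align*}
J_1&=-\frac12\,\EE\iint\rho(x_1+z)\,\nabla_z\big((1+v)^2\big)(x_1)\;N\nabla^1_z\Psi\;\nu(\dd z)\dd x_1,\\
J_2&=-\frac12\,\EE\int\frac{\nabla_z\rho}{\rho}(x_1)\;N\nabla_z^1\Psi\;\nu(\dd z).
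\end{align*}
In $J_1$ the expectation is over $X^\circ$ only. Integrating \eqref{eq:dPsi} along a segment and using \eqref{eq:chib}, we get
\begin{equation}\label{eq:jump}
|N\nabla_z^1\Psi|\lesssim\bar\delta|z|,\qquad|N\nabla^1_z\Psi-\nabla_z\chi(x_1)|\lesssim|z|/N .
\end{equation}
The first bound and the Cauchy--Schwarz inequality give $|J_1|\lesssim I^{1/2}\EE[\bar\delta^2]^{1/2}\lesssim(I\fh)^{1/2}$. Define
\[
\widetilde S\chi:=\frac1{2\rho}\int\nabla_z\rho\,\nabla_z\chi\,\nu(\dd z).
\]
The second bound in \eqref{eq:jump} gives $|J_2+\EE\langle\widetilde S\chi,\mu\rangle|\lesssim1/N$. Also $-\langle\chi,\cL\rho\rangle=\langle\widetilde S\chi,\rho\rangle$, and $|\langle\chi,R\rangle|\lesssim\bar\delta\|R\|_{\LL^\infty}$ since $R$ has zero mean. Altogether,
\begin{multline*}
\big|\EE[Q_\varphi(\xi)+\partial_t\Psi]+\cA(f,\Psi)\big|\\
\lesssim\big|\EE[Q_{\varphi+\chi}(\xi)]\big|+\big|\EE\langle(S_\rho-\widetilde S)\chi,\xi\rangle\big|+(I\fh)^{1/2}+\fh+\|R\|_{\LL^\infty}^2 .
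\end{multline*}
By \eqref{eq:Sbound}, the linear operator $S_\rho-\widetilde S$ satisfies $\|(S_\rho-\widetilde S)\chi\|_{\LL^\infty}\le C\|\nabla\chi\|_{\LL^\infty}$. In the second term we apply the first identity in \eqref{eq:loo}, replace $\chi$ by $\chi^\circ$ using \eqref{eq:chib}, and apply the second identity. This term is then $\lesssim1/N+\EE[\bar\delta\|v\|_{\LL^2}]\lesssim\fh+(I\fh)^{1/2}$. For the first term we use Lemma \ref{lem:sing} with $\Lambda=(C|k|^p/\eta)^{1/\gamma}$, assuming as we may that $\eta\le1$. We obtain
\begin{equation}\label{eq:mode}
\big|\EE[Q_\varphi(\xi)+\partial_t\Psi]+\cA(f,\Psi)\big|\le\eta I+C_{\lambda,\eta}|k|^{p'}\big(\fh+\|R\|_{\LL^\infty}^2\big),
\end{equation}
where $p'\ge p$ depends only on $d$ and the exponents.

For a general $\varphi$, we expand $\varphi_t=\int\varphi_t+\sum_ja_j(t)\,w_j(k_j\cdot x)$ in sines and cosines. We set $\Psi^\varphi=\sum_ja_j(t)\Psi_j$, where $\Psi_j$ is the corrector \eqref{eq:Psi} of the $j$-th mode. Take $n_0\ge p'+d+1$, so that $|a_j|+|a_j'|\le C|\varphi|_*|k_j|^{-p'-d-1}$. Since $|\Psi_j|\le4\pi^2\lambda\delta_{k_j}^2$, Lemma \ref{lem:conc} gives (a). It also bounds the additional term $\sum_ja_j'\Psi_j$ in $\partial_t\Psi^\varphi$, so (c) follows by summing \eqref{eq:mode}. Finally, (b) follows from \eqref{eq:jump}, with $\Xi=\sum_{k\neq0}|k|^{-d-1}(\delta_k+1/N)$. \qed

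\subsection{Conclusion}\label{sec:concl}

\textsc{Step 1: the regular setting.} Take $\varphi=-\log\rho$, and let $M\ge1$ be an upper bound for $\sup_t|\varphi|_*+\int_0^T|\varphi|_*\dd t$. Choose $\lambda$ with $C_d\lambda M\le1/2$, and $\eta=1/(4M)$. By (a), the corrected entropy
\[
\mathcal H(t):=h(f^N_t)+\frac1N+\int f_t^N\Psi^\varphi
\]
lies between $\frac12(h+\frac1N)$ and $\frac32(h+\frac1N)$. Lemma \ref{lem:ent}, \eqref{eq:gen} and (c) give
\[
\mathcal H'\le-\tfrac12I(f_t^N)+C|\varphi|_*\big(\mathcal H+N^{-\theta}\big)+C\|R\|_{\LL^\infty}^2 .
\]
By Gronwall's lemma,
\begin{equation}\label{eq:final}
\sup_{t\le T}h(f^N_t)+\int_0^TI(f^N_t)\,\dd t\le C\Big(h(f_0^N)+N^{-\theta}+\int_0^T\|R_t\|_{\LL^\infty}^2\dd t\Big),
\end{equation}
where $C$ depends on $\rho$ and $T$ only through $M$.

\medskip\noindent
\textsc{Step 2: approximation.} Now let $\rho$ be the solution in Assumption \ref{assump}, and fix $N$. The particle system for a smooth kernel $\widetilde K$ corresponds to the residual $R=\nabla\rho\cdot(\widetilde K-K)*\rho$. We extend the entropy bound in \eqref{eq:final} by successive limits, using the lower semicontinuity of $H$.

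If $\sigma=2$, we use the generators $-c_0(-\Delta)^{\sigma'/2}$ with $\sigma'\uparrow2$. They satisfy point 1 of Assumption \ref{assump} with uniform constants and a fixed exponent in $(\tau,2)$, for which \eqref{eq:exp} still holds. Indeed, $\int|z|^2\nu(\dd z)$ is controlled by the symbol at the $d$ coordinate vectors. The additional residual tends to zero, and the laws converge because the drift is smooth.

A general $f_0^N$ is approximated by convolution with the heat kernel. This converges in $\LL^1$ and does not increase $\int f_0^N\log f_0^N$.

In \textbf{Case 2}, $\widetilde K=K*V_\eps$ is smooth, odd and divergence-free, and $|\widetilde K(x)|\le CA|x|^{-s-1}$ uniformly in $\eps$. This bound is clear for $|x|\ge\eps$. For $|x|<\eps$, oddness gives
\[
|\widetilde K(x)|=\Big|\int_{|y|\le2\eps}K(y)\big(V_\eps(x-y)-V_\eps(x)\big)\dd y\Big|\le CA\,\eps^{-s-1}.
\]
Since $V$ is even, $\|R_t\|_{\LL^\infty}\le C\eps^2\|\nabla\rho_t\|_{C^2}^2$, and the estimate of the theorem follows.

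In \textbf{Case 1}, we use the truncated kernels $K^\eta$ of Appendix \ref{sec:coll}. They satisfy point 2 of Assumption \ref{assump} uniformly in $\eta$. As $\eta\to0$, the residual tends to zero by dominated convergence, and the laws converge in total variation by Lemma \ref{lem:coll}.

\medskip\noindent
\textsc{Step 3: uniformity in time.} The energy estimate for \eqref{eq:PDE} gives $\|\rho_t-1\|_{\LL^2}\le Ce^{-c_0t}$. If $\rho$ is bounded in every $C^n$, then by interpolation and the equation, $\rho_t-1$ and $\partial_t\rho_t$ decay exponentially in every $C^n$. Hence $M$ and $\int_0^T\|\nabla\rho_t\|_{C^2}^4\dd t$ can be bounded independently of $T$. \qed

\section{Proofs of Corollary \ref{cor} and Theorem \ref{th:clt}}\label{sec:clt}

\begin{proof}[Proof of Corollary \ref{cor}]
The first bound follows from the subadditivity estimate $H(f^{N,j}_t|\rho_t^{\otimes j})\le\frac{2j}NH(f_t^N|\rho_t^{\otimes N})$ and Pinsker's inequality. For the other two we use Lemma \ref{lem:conc}, whose proof needs no regularity of $f$. We apply it to $x\mapsto\delta_x$, which is bounded in $\HH^{-r}$ for $r>d/2$, and to $x\mapsto V_\eta(\cdot-x)$, whose $\HH^r$ norm is at most $C_r\eta^{-r-d/2}$. Finally, $\|V_\eta*\rho_t-\rho_t\|_{\HH^r}\le C_r\eta^2$.
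\end{proof}

\begin{proof}[Proof of Theorem \ref{th:clt}]
\textsc{Step 1: the backward equation.} Since $K$ is divergence-free,
\[
S_\rho\varphi=(K*\rho)\cdot\nabla\varphi+\sum_{j=1}^dK_j*(\varphi\,\partial_j\rho).
\]
Choose $r\in[0,1]$ with $s+1-d<r<\sigma$. Oddness bounds the $n$-th Fourier coefficient of $K$ by $\int|K(x)||\sin2\pi n\cdot x|\dd x\le C|n|^r$. So $S_\rho$ is a smooth transport operator plus an operator of order less than $\sigma$. The latter is absorbed by the dissipation in every $\HH^n$ energy estimate, and the Galerkin method gives a unique smooth solution of \eqref{eq:back}.

As in Section \ref{sec:concl}, we keep $\rho$ and $\varphi$ fixed and pass to the regular setting. Let $R'$ be the residual of $\varphi$ in \eqref{eq:back} for the regularized kernel and noise, and let $r_0=\sup_t(\|R\|_{\LL^\infty}+\|R'\|_{\LL^\infty})$. After the limits of Section \ref{sec:concl}, $r_0\le C\eps_N^2$. It is therefore enough to prove the theorem in the regular setting, with $r_0$ bounded and with $C\sqrt N(N^{-\theta}+r_0)$ on the right-hand side.

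\medskip\noindent
\textsc{Step 2: the corrected observable.} Take $\lambda=1$, and set
\[
Y=\sqrt N\big(\langle\varphi,\xi\rangle+\Psi^\varphi\big),\qquad f=f_t^N .
\]
By (b), $|\nabla_z^jY|\le CN^{-1/2}|z|$. We have the chain rule
\begin{equation}\label{eq:chain}
\frac{\dd}{\dd t}\int fe^{\ii Y}=\ii\,\mathcal D(fe^{\ii Y})+\sum_{j=1}^N\EE\int e^{\ii Y}\big(e^{\ii\nabla^j_zY}-1-\ii\nabla_z^jY\big)\nu(\dd z),
\end{equation}
where $\mathcal D(g):=\int g\,\partial_tY+\cA(g,Y)$ is linear in $g$. Indeed, for finite $\nu$ the jump part of $\cA(g,F)$ equals $\sum_j\iint g\,\nabla_z^jF\,\nu(\dd z)\dd X$, so the required identity for $\cA(f,e^{\ii Y})$ is immediate. It extends to general $\nu$ by dominated convergence.

Let $g$ be a symmetric positive Lipschitz probability density. The equations for $\varphi$ and $\rho$ give
\[
N^{-1/2}\mathcal D(g)=\int g\,\big(Q_\varphi(\xi)+\partial_t\Psi^\varphi+\langle R',\xi\rangle-\langle\varphi,R\rangle\big)+\cA(g,\Psi^\varphi).
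\]
By (c), therefore,
\begin{equation}\label{eq:drift}
|\mathcal D(g)|\le C\sqrt N\big(I(g)+h(g)+N^{-\theta}+r_0\big).
\end{equation}
We apply this to $f$, and to the normalized densities $g$ proportional to $f(2+\cos Y)$ and $f(2+\sin Y)$. For these, $1/3\le g/f\le3$ and $|\nabla^1_z\sqrt{g/f}|\le CN^{-1/2}|z|$. Hence $I(g)\le C(I(f)+1/N)$. With $G=f/\rho^{\otimes N}$, we also have
\[
Nh(g)\le\log3+3\int f\,(\log G)_+\le3Nh(f)+3 .
\]
By linearity, $|\mathcal D(fe^{\ii Y})|$ is bounded by the right-hand side of \eqref{eq:drift} with $g=f$.

\medskip\noindent
\textsc{Step 3: the variance.} Let $\psi=\int(\nabla_z\varphi)^2\nu(\dd z)=\cL(\varphi^2)-2\varphi\cL\varphi$. By (b), $\sqrt N\nabla^j_zY=\nabla_z\varphi(x_j)+O(\Xi|z|)$. By Taylor's formula, the last term in \eqref{eq:chain} is
\[
-\tfrac12\EE\big[e^{\ii Y}\langle\psi,\mu\rangle\big]+O\big(\EE[\Xi]+N^{-1/2}\big)=-\tfrac12\langle\psi,\rho\rangle\,\EE[e^{\ii Y}]+O\big((h(f)+1/N)^{1/2}\big),
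\]
where we used Lemma \ref{lem:conc}. We integrate \eqref{eq:chain}, and use \eqref{eq:final} together with $N^{-\theta/2}\le N^{1/2-\theta}$. This yields
\[
\EE[e^{\ii Y_T}]=\exp\Big(-\frac12\int_0^T\langle\psi_t,\rho_t\rangle\dd t\Big)\,\EE[e^{\ii Y_0}]+O\big(\sqrt N(N^{-\theta}+r_0)\big).
\]
By (a), removing $\Psi^\varphi$ from $Y_0$ and $Y_T$ produces an error of the same order. At time $0$ the particles are independent, so $\EE[e^{\ii\sqrt N\langle\varphi_0,\xi\rangle}]=e^{-\mathrm{Var}_{\rho_0}(\varphi_0)/2}+O(N^{-1/2})$. This proves the estimate. Applying it to the multiples of $\varphi_T$ gives the convergence in law.
\end{proof}

\appendix
\section{Intermediate lemmas}\label{sec:app}

\subsection{The contact set: proof of Lemma \ref{lem:1d}}

Let $\bar\rho=\|\rho\|_{\LL^\infty}$, so that $D''\ge-\bar\rho$. The inverse of $c'$ is $\iota(y)=\lambda\,\mathrm{sign}(y)|y|^{1/\alpha}$. It is increasing, and its Lipschitz constant on $[-\bar\delta,\bar\delta]$ is at most $\alpha^{-1}\bar\delta^{\,\kappa}$.

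\medskip\noindent
(i) The one-sided derivatives of $D$ satisfy $D'_-\le D'_+$. If $a$ is a maximizer for $b$, then $D'_+(a)\le c'(a-b)\le D'_-(a)$. So $D$ is differentiable at $a$, and
\[
b=P(a):=a-\iota(D'(a)).
\]
In particular $|a-b|\le\lambda\delta^{1/\alpha}$ and $0\le\widehat D(b)-D(b)\le\delta|a-b|\le\lambda\delta^2$. Limits of maximizers are maximizers, so $\mathcal C$ is closed. It is also periodic.

Let $a_1<a_2$ be maximizers for $b_1$ and $b_2$. Adding the two optimality inequalities gives $\int_{a_1}^{a_2}[c'(z-b_2)-c'(z-b_1)]\dd z\le0$, so $b_1\le b_2$. Since $D'(a_1)-D'(a_2)\le\bar\rho(a_2-a_1)$, we also have $b_2-b_1\le(1+\bar\rho/\alpha)(a_2-a_1)$. The map $P:\mathcal C\to\RR$ is nondecreasing and onto. It therefore takes the same value at both ends of each component of $\RR\setminus\mathcal C$, and we extend it by that value. All the stated bounds are preserved.

\medskip\noindent
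(ii) Let $a\in\mathcal C$ and $z=a-P(a)$. Since $c'$ is $\alpha$-H\"older, optimality gives
\[
D(a+2r)+D(a-2r)-2D(a)\le c(z+2r)+c(z-2r)-2c(z)\le C_\lambda r^{1+\alpha}.
\]
The left-hand side equals $\int_\RR(2r-|y-a|)_+D''(\dd y)$, which is at least
\[
r\,\mu\{x:\mathrm{dist}_\TT(k\cdot x,a)\le r\}-4\bar\rho r^2 .
\]
This proves the claim for $r\le1$. For $r>1$ it is trivial.

\medskip\noindent
(iii) Let $e=\|D'-\widetilde D'\|_{\LL^\infty}$, and fix $y$. By symmetry we may assume that $b:=P(y)<\tilde b:=\widetilde P(y)$. By (i), there are $\tilde a\le y\le a$ such that $a$ is a maximizer for $(D,b)$ and $\tilde a$ is a maximizer for $(\widetilde D,\tilde b)$. If $\tilde a<a$, adding the two optimality inequalities gives
\[
\int_{\tilde a}^a\big[c'(z-b)-c'(z-\tilde b)\big]\dd z\le\int_{\tilde a}^a(D'-\widetilde D')\le e\,(a-\tilde a).
\]
So $c'(z-b)-c'(z-\tilde b)\le e$ for some $z\in[\tilde a,a]$. If $\tilde a=a$, this holds at $z=a$ by the first order conditions. Moreover,
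\[
-\bar\delta\le c'(\tilde a-\tilde b)\le c'(z-\tilde b)\le c'(z-b)\le c'(a-b)\le\bar\delta .
\]
Applying $\iota$, we get $\tilde b-b=(z-b)-(z-\tilde b)\le\alpha^{-1}\bar\delta^{\,\kappa}e$. \qed

\subsection{Potential estimates: proof of Lemma \ref{lem:kato}}

Since $0<\tau<s<d$, for all $y,z\in\TT^d$ and $r\ge0$ we have
\[
\int|z-x|^{\tau-d}|x-y|^{-s}\,\mathbf 1_{\{|x-y|\ge r\}}\dd x\le C\max\{|z-y|,r\}^{\tau-s}.
\]
For $r\le2|z-y|$ this is the usual bound on the convolution of two Riesz kernels. For $r>2|z-y|$ it follows from $|z-x|\ge|x-y|/2$.

Fix $z$, and let $E_r=\{y:\max\{|z-y|,\varrho_m(y)\}<r\}$. If $y_0\in E_r$, then $E_r\subset B(y_0,2r)$ and $2r>\varrho_m(y_0)$. Hence $m(E_r)\le\min\{1,A_0(2r)^\alpha\}$. Since $0<s-\tau<\alpha$, we conclude that
\[
\cG*\cU_m(z)\le C\int_0^\infty r^{\tau-s-1}m(E_r)\,\dd r\le C(1+A_0).
\]

For the second claim we may assume that $W$ is bounded and positive. Let $\mathcal T=W^{1/2}(1-\Delta)^{-\tau/4}$. The operator $\mathcal T\mathcal T^*$ has kernel $W^{1/2}(x)\cG(x-y)W^{1/2}(y)$. Schur's test with the function $W^{1/2}$ gives $\|\mathcal T\|^2_{\LL^2\to\LL^2}\le\|\cG*W\|_{\LL^\infty}$. \qed

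\subsection{Absence of collisions: proof of Lemma \ref{lem:coll}}\label{sec:coll}

Here constants may depend on $N$, and $s=0$ stands for the logarithmic case. The potential $g_s$ is even and smooth away from the origin. Near the origin it differs by a smooth function from a positive multiple of $|x|^{-s}$, or of $-\log|x|$. Let $K^\eta=J\nabla\big((1-\zeta(\cdot/\eta))g_s\big)$, where $\zeta$ is smooth, even, supported in the unit ball and equal to $1$ near $0$. Let $r(X)=\min_{i\ne j}|x_i-x_j|$. The system with kernel $K^\eta$ has a unique global solution $X^\eta$, which solves \eqref{eq:SDE} until $r\le\eta$. It suffices to show that
\begin{equation}\label{eq:nocoll}
\PP\Big(\inf_{t\le T}r(X^\eta_t)\le\eta\Big)\longrightarrow0\qquad\text{as }\eta\to0 .
\end{equation}
By absolute continuity, we may assume that the initial law is uniform. This law is invariant.

Let $E=\sum_{i<j}(g_s(x_i-x_j)-\min g_s+1)$. Set $\Phi=\log E$ if $s>0$, and $\Phi=E$ if $s=0$. In both cases,
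\[
C^{-1}\log(1/r)-C\le\Phi\le C|\log r|+C,\qquad|\nabla\Phi|\le C/r .
\]
Let $F=\zeta_1(\Phi/M)$, where $\zeta_1$ is smooth, vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Then $F$ is smooth, and $\|F\|_{\LL^2}\to0$ as $M\to\infty$. Since $d\ge2$,
\[
\|\nabla F\|_{\LL^2}^2\le CM^{-2}\int_{r\ge e^{-CM}}r^{-2}\,\dd X\le C/M .
\]
Fix $M$, and take $\eta$ so small that $F=1$ on $\{r\le2\eta\}$. On the support of $\nabla F$ the drift is $\bb_i=N^{-1}J\nabla_{x_i}E$, so $\bb\cdot\nabla F=0$.

We now use the forward and backward martingale decomposition of Lyons and Zheng \cite{LZ}. The stationary process $X^\eta$ and its time reversal have generators $\sum_i\cL_i\pm\bb\cdot\nabla$, and these agree on $F$. Let $\mathcal M$ and $\widehat{\mathcal M}$ be the corresponding Dynkin martingales of $F$. For each $t\le T$, almost surely,
\[
2\big(F(X^\eta_t)-F(X^\eta_0)\big)=\mathcal M_t-\widehat{\mathcal M}_T+\widehat{\mathcal M}_{T-t}.
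\]
Both martingales have second moment at most $CT\|\nabla F\|_{\LL^2}^2$. By Doob's inequality, the probability in \eqref{eq:nocoll} is at most
\[
\EE\Big[\sup_{t\le T}F(X_t^\eta)^2\Big]\le C\big(\|F\|_{\LL^2}^2+T\|\nabla F\|_{\LL^2}^2\big).
\]
We let $\eta\to0$, and then $M\to\infty$. \qed

\end{document}
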